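# Size-conditioned trees with bivariate states: three universal scaling limits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider random trees whose vertices carry a label in $\mathbb Z_+$ and one of finitely many types, and whose generating functions solve a positive, irreducible, non-linear system with one catalytic variable. The system may have any order and may contain boundary terms. We prove that these trees, conditioned to have size $n$ and rescaled, always converge in the Gromov–Hausdorff–Prokhorov sense, and that exactly three limits occur up to a scale factor. One is the Brownian tree, at scale $n^{1/2}$. Another appears at scale $n^{3/4}$ and is the only possible limit without boundary terms. The third appears at the transition between these two, at scale $n^{1/2}$. Each is described by an explicit recursion for the moments of its distances. In particular, this answers a universality question of Chapuy.

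## Introduction

Let $\kappa\ge1$ and $\mathbb S=\mathbb Z_+\times\{1,\dots,\kappa\}$. We call $(p,i)\in\mathbb S$ a *state*, $p$ its *label* and $i$ its *type*. Fix a finite, possibly empty, set $\mathsf K\subset\mathbb S$ and series with non-negative coefficients
$$\Phi_i(z,u,y,t)=\sum_{s\ge1,\ \nu\in\mathbb Z,\ \mathbf k\in\mathbb Z_+^\kappa,\ \mathbf l\in\mathbb Z_+^{\mathsf K}}W_i(s,\nu,\mathbf k,\mathbf l)\,z^su^\nu y^{\mathbf k}t^{\mathbf l},\qquad 1\le i\le\kappa,$$
which converge for all $z,y,t$ and all $u\ne0$.

These series describe a family of finite rooted plane trees. A vertex of type $i$ follows a rule $(s,\nu,\mathbf k,\mathbf l)$, which gives it a mass $s$ and a weight $W_i(s,\nu,\mathbf k,\mathbf l)>0$. It has, in a fixed order, $k_j$ *free* children of type $j$ for each $j$, and $l_b$ *reset* children in state $b$ for each $b\in\mathsf K$. Its label is $\nu$ plus the sum of the labels of its free children, and all labels must be non-negative. The weight of a tree $\tau$ is the product of the weights of its vertices, and its size $|\tau|$ is the sum of their masses.

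Let $G_{p,i}(z)$ be the generating function of the trees with root state $(p,i)$, and $G_i(z,u)=\sum_pG_{p,i}(z)u^p$. Then
$$G=\big[\Phi(z,u,G,EG)\big]_+,\tag{1}$$
where $[\cdot]_+$ keeps the non-negative powers of $u$ and $EG=(G_b(z))_{b\in\mathsf K}$. Positive equations with one catalytic variable, written with iterates of $\Delta F=(F-F|_{u=0})/u$ and with boundary terms $[u^p]F$, take this form when the series $\Delta^kF$ are used as unknowns. They govern decompositions of planar maps, Tamari intervals and parking on trees. Given a state $o$, let $\tau_n$ be a tree of size $n$ with root state $o$, chosen proportionally to its weight, and let $\mu_n$ be its normalized mass measure. We want to find the scaling limit of $(\tau_n,\mu_n)$.

Along the path from the root to a $\mu_n$-random vertex, the size and the state of the current subtree form a Markov chain $(X,J)$ with $X$ non-increasing. When $J$ takes finitely many values, Haas and Stephenson [17] found the scaling limits of such chains. Their aim was to extend the theory of Markov branching trees [16] to several types, which they did in [18]. For irreducible critical Galton–Watson trees with finitely many types and finite variance, the limit is always the Brownian tree [3, 22, 18, 2]. Here $J$ takes infinitely many values, and other limits appear.

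Let us recall what is known about (1). For one non-linear polynomial equation without boundary terms, the coefficients are of order $\rho^{-n}n^{-5/2}$. This was proved for order one in [11], for order two under an extra assumption in [10], and for all orders by Contat and Curien [9]. Linear systems are treated in [4]. Using the theory of Bertoin, Curien and Riera [6], Contat and Curien also proved that the corresponding critical Boltzmann trees, started from a large label and *not* conditioned on their size, converge to the Brownian growth-fragmentation tree. For trees of a given size, they had conjectured in [8] a scaling limit at scale $n^{3/4}$ for parked Cayley trees. Chapuy [7] found the limit law of a typical height in Tamari intervals, and asked whether this law and the exponent $3/4$ are universal for decomposition trees of positive catalytic equations.

We show that $\tau_n$ has a scaling limit for every irreducible, aperiodic, non-linear system (1). There are three regimes, defined precisely in Section 2.

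- In the **free regime**, which always holds when $\mathsf K=\emptyset$, distances are of order $n^{3/4}$. The limit is a universal tree in which the depth of a random point has Chapuy's law.
- In the **pinned regime**, resets dominate. Distances are of order $n^{1/2}$ and the limit is the Brownian tree.
- In the **critical regime**, distances are of order $n^{1/2}$, but the limit is a third universal tree, which seems to be new.

The proof locates a cusp on the curve $u\mapsto G(\rho,u)$ and unfolds it. This gives a universal approximation of the inverse of the linearized equation, from which we compute all joint moments of distances. Several ideas come from earlier work. The random walk behind the linearized equation is central in [9], and the double point in Section 4.3 is that of the kernel method [23]. Lyapunov–Schmidt reduction for infinite positive systems is used in [20], and moments of additive functionals are computed by singularity analysis in [12]. The passage from sampled subtrees to the whole tree follows Aldous [3]. The three counting exponents that we meet are those of composition schemes [5], and an analogous transition is known for block-weighted maps [14].

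**Contents.** 1. Tree functionals and limiting moments. 2. Details on the labelled trees. 3. Pinned regime. 4. Critical and free regimes. 5. Proof of the main theorem. 6. Applications. 7. Appendix.

## 1. Tree functionals and limiting moments

### 1.1 Monomials

Write $\tau_x$ for the subtree of $\tau$ rooted at $x$. Set $Z(\tau)=|\tau|$ and, for a functional $N$,
$$IN(\tau)=\sum_{x\ne\text{root}}N(\tau_x).$$
A *monomial* is an expression built from $Z$ by taking products and applying $I$. Let $k(N)$ and $m(N)$ be the numbers of symbols $Z$ and $I$ in it. Every monomial is a product $N_1\cdots N_j$ of factors of the form $Z$ or $IN'$. For $X\subset\{1,\dots,j\}$ we put $N_X=\prod_{i\in X}N_i$. If $N_i=IN'$, we let $N^{(i)}$ be $N$ with this factor replaced by $N'$.

Let $V_1,V_2,\dots$ be independent vertices of $\tau$, chosen proportionally to their mass, and let $H_{ij}$ be the depth of the last common ancestor of $V_i$ and $V_j$.

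**Lemma 1.1.** *Let $\Pi$ be a product of $m$ of the variables $H_{ij}$, $1\le i,j\le k$. Then $|\tau|^k\,\mathbb E[\Pi\mid\tau]$ is a finite sum of monomials with $k(N)=k$ and $m(N)\le m$. The list of these monomials depends only on $\Pi$.*

*Proof.* Consider a partially ordered set with $k$ maximal "mass" elements and $m$ "plain" elements, each below some mass element. Count its maps into $\tau$ with the following properties. Plain elements go to non-root vertices, $x<x'$ means strict ancestry if $x'$ is plain and weak ancestry otherwise, and each mass element is weighted by the mass of its image. Since $H_{ij}$ counts non-root common ancestors, our quantity is such a count.

If the predecessors of each element form a chain, the count is a monomial. Otherwise two incomparable plain elements $x,x'$ have a common upper bound, so their images are comparable. The count then splits into the three cases $x<x'$, $x'<x$ and $x=x'$. We conclude by induction on $m$ and on the number of incomparable pairs. ∎

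### 1.2 The limiting moments

Each regime comes with the following constants.

| regime | $\gamma$ | $\alpha$ | $\beta$ | $\theta$ |
|---|---|---|---|---|
| pinned | $1/2$ | $1/2$ | $1/2$ | – |
| critical | $1/2$ | $2/3$ | $1/9$ | $3$ |
| free | $3/4$ | $3/2$ | $1/6$ | $0$ |

In the critical and free regimes, a *scalar profile* is a rational function of $\zeta$ which vanishes at infinity and has no pole outside $\{0,-1\}$. We set $F_Z(\zeta)=1/\zeta$ and
$$\mathcal RF(\zeta)=\frac{F(\zeta)-F(1)}{\zeta(1-\zeta^2)}+\frac{\theta F(1)}{\zeta}.\tag{2}$$
In the pinned regime, scalar profiles are constants, $F_Z=1$ and $\mathcal RF=F$. For a monomial $N\ne Z$, define recursively
$$S_N=\sum_{i:\,N_i\ne Z}F_{N^{(i)}}+\sum_{\{X,X^c\}}F_{N_X}F_{N_{X^c}},\qquad F_N=\mathcal RS_N,\tag{3}$$
where the second sum is over unordered partitions of the factors into two non-empty sets. Finally, with $k=k(N)$ and $m=m(N)$, set $\mathfrak m(Z)=1$ and
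$$\mathfrak m(N)=\frac{\beta^{k-2}\,\Gamma(2-\alpha)}{\Gamma(k+\gamma m-\alpha)}\,S_N(1).\tag{4}$$
One checks that $S_{Z^2}(1)=1$ and $S_{Z^3}(1)=(2-\alpha)/\beta$ in each regime.

**Lemma 1.2.** *For $m\ge1$, the number $m!\,\mathfrak m(I^mZ)$ equals*
$$\begin{cases}2^m\,\Gamma(1+m/2)&\text{(pinned)},\\[2pt] \dfrac{3\,\Gamma(1/3)\,(m-1)!}{\Gamma(1/3+m/2)}\,[y^{m-1}]\,(1-3y)^{-2}(1-y)^{-m/2}&\text{(critical)},\\[8pt] 2^{3m/2}\,\Gamma(1+3m/4)/\Gamma(1+m/2)&\text{(free)}.\end{cases}\tag{5}$$
*In each case it is at most $(Cm)^{m/2}$.*

*Proof.* We have $S_{I^mZ}=\mathcal R^{m-1}F_Z$, which settles the pinned case. In the other cases, the formal series $\Psi=\sum_jx^j\mathcal R^jF_Z$ satisfies
$$\big(\zeta(1-\zeta^2)-x\big)\Psi(\zeta)=(1-\zeta^2)\big(1+\theta x\Psi(1)\big)-x\Psi(1).$$
Substitute $\zeta=\sqrt{1-y}$, where $y=x(1-y)^{-1/2}$. This gives $x\Psi(1)=y/(1-\theta y)$. By Lagrange inversion,
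$$S_{I^mZ}(1)=m^{-1}[y^{m-1}](1-\theta y)^{-2}(1-y)^{-m/2}.$$
The duplication formula and Stirling's formula finish the proof. ∎

## 2. Details on the labelled trees

We work under the following assumption.

> **Hypothesis (H).** There is a set $\mathcal C$, containing all but finitely many states, such that:
>
> (i) for any two states of $\mathcal C$, some tree with root in the first state has a vertex in the second state, joined to the root by a non-empty line of free children;
>
> (ii) $\Phi$ is not affine in $y$;
>
> (iii) $\mathsf K\subset\mathcal C$, and each $b\in\mathsf K$ is the state of a reset child in some tree with root in $\mathcal C$;
>
> (iv) $o\in\mathcal C$, and trees of size $n$ with root state $o$ exist for all large $n$.

**Linearization.** Let $\rho$ be the supremum of the $z>0$ such that $G(z,u)$ is finite for some $u>0$, and let $R$ be the radius of convergence of $G(\rho,\cdot)$. Let $\mathcal W_r$ be the Banach space of vectors of power series $g(u)$ with $\sum|g_{p,i}|r^p<\infty$. Evaluating the derivatives of $\Phi$ at $(z,u,G(z,u),EG(z))$, we set
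$$\varphi(z,u)=\partial_y\Phi,\qquad M(z)g=[\varphi g]_+,\qquad U_0(z)=[z\partial_z\Phi]_+,\qquad U_b(z)=[\partial_{t_b}\Phi]_+\quad(b\in\mathsf K).$$
With $U=(U_b)_{b\in\mathsf K}$, put
$$T=1-M,\qquad\mathcal M=M+UE,\qquad J=E\sum_{k\ge0}M^kU.$$
Thus $\mathcal M$ is the differential of the right-hand side of (1), and $J$ is a $\mathsf K\times\mathsf K$ matrix. In this section, an omitted argument $z$ means $z=\rho$.

By (i), $\varphi(z,u)$ is irreducible for positive arguments, and its graph has cycles with positive and with negative total exponent of $u$. Let $\lambda(z,u)$ be its Perron root. By (i) and (iii), $J$ has positive entries. Let $\varrho$ be its Perron root, with $\varrho=0$ if $\mathsf K=\emptyset$, and set
$$\lambda_*=\inf_{0<u\le R}\lambda(\rho,u).$$
We will see that $\max(\lambda_*,\varrho)=1$. The regime is **pinned** if $\lambda_*<1$, **critical** if $\lambda_*=\varrho=1$, and **free** if $\varrho<1$.

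**Theorem 2.1.** *Assume* (H). *There is a constant $c>0$ such that*
$$\Big(\tau_n,\ \frac{d_{\rm gr}}{c\,n^\gamma},\ \mu_n\Big)\ \xrightarrow[n\to\infty]{(d)}\ \mathcal T$$
*for the rooted Gromov–Hausdorff–Prokhorov topology. The limit is a compact measured real tree whose law depends only on the regime. Moreover:*

1. *The joint moments of the variables $H_{ij}$ in $\mathcal T$ are obtained from Lemma 1.1 by keeping the monomials with $m(N)=m$ and replacing each by $\mathfrak m(N)$. The depth of a random point has the moments (5).*
2. *All moments of the rescaled height of $\tau_n$ converge to those of the height of $\mathcal T$.*
3. *In the pinned regime, $\mathcal T$ is a multiple of the Brownian tree. All three regimes occur, and no two of the limits are multiples of each other in law.*

**Remark: possible extensions.** We expect the free limit to be the Brownian growth-fragmentation tree started from $0$ and conditioned to have mass $1$. We expect the critical limit to be a $3/2$-stable tree decorated by copies of the free one, in the sense of [24]. We do not prove these identifications, and we do not treat the labels, periodic systems or heavy-tailed weights.

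### 2.1 The singular point

For positive $(z,t)$, let $\hat G(z,t;\cdot)$ be the minimal non-negative solution of the *frozen equation* $g=[\Phi(z,u,g,t)]_+$. It counts trees in which reset children are leaves of weight $t_b$, so that $G(z,\cdot)=\hat G(z,EG(z);\cdot)$.

For any convergent solution $g$, the negative part $P_g=[\Phi(z,\cdot,g,t)]_-$ is analytic on $\mathbb C\setminus\{0\}$, and $y=g(u)$ solves
$$y+P=\Phi(z,u,y,t),\qquad P=P_g(u).\tag{6}$$
For $g=\hat G$, the function $P_g$ is non-negative and non-increasing on $(0,\infty)$.

**Lemma 2.2.** *Suppose that $\hat G(z,t;\cdot)$ has a radius of convergence $\hat R>0$. Then $\hat R<\infty$, $\hat G(\hat R)<\infty$, and $\partial_y\Phi(z,\hat R,\hat G(\hat R),t)$ has Perron root $1$.*

*Proof.* Fix $0<r<\hat R$ and let $u\in[r,\hat R)$. Then $P_i(u)\le C\hat G_i(u)$, so (6) gives $\hat G_i\ge c(1+u)^{-C}\hat G_j$ whenever $\Phi_i$ depends on $y_j$. By irreducibility this holds for all $i,j$. By (ii), also $\hat G_i\ge c(1+u)^{-C}\hat G_j\hat G_l$ for some $i,j,l$. Hence $\hat G(u)\le C(1+u)^C$, with a new constant. Since $\hat G$ is not a polynomial, the first two claims follow.

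If the Perron root were less than $1$, the implicit function theorem in (6) would continue $\hat G$ through $\hat R$, against Pringsheim's theorem.

Suppose it is greater than $1$. Expand $\partial_y\Phi$ according to the rule, the position of a distinguished free child and the labels of the other free children. Keep finitely many terms, forming an irreducible matrix $\sum_{|j|\le L}\varphi'_ju^j$ with Perron root $\lambda'>1$ and left eigenvector $\ell'>0$ at $u=\hat R$. For large $p$ we have $\hat G_p\ge\sum_j\varphi'_j\hat G_{p-j}$. Indeed the distinguished child then has the unique largest label, so no tree is counted twice. The tails $\Xi_p=\sum_{p'\ge p}\hat R^{p'}\ell'\hat G_{p'}$ thus satisfy $\Xi_p\ge\lambda'\Xi_{p+L}$. They decay exponentially, which contradicts the definition of $\hat R$. ∎

**Lemma 2.3.** *We have $0<\rho<\infty$, $0<R<\infty$, $G(\rho,R)<\infty$ and $\lambda(\rho,R)=1$. The matrix $J$ is finite and $\varrho\le1$.*

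*Proof.* At $u=1$, dropping all constraints on labels dominates $G$ by the solution of a finite analytic system, so $\rho>0$. By (i), $G_o(z)\ge cz^sG_o(z)$ for some $s\ge1$, so $\rho<\infty$.

Let $z\uparrow\rho$, and let $R(z)$ be the radius of $G(z,\cdot)$, which is non-increasing. By Lemma 2.2, $\lambda(z,R(z))=1$. A cycle of negative exponent then shows that $R(z)\ge r_0>0$. The non-zero entries of $\varphi=\varphi(z,R(z))$ are bounded below, and hence above, since each lies on a cycle. By (ii), some $G_j(z,R(z))$ is bounded. By (i) and (iii), so is $t=EG(z)$.

At $u=R(z)$, (6) gives
$$G\le\Phi(z,u,0,t)+\tilde\varphi G,\qquad\tilde\varphi=\int_0^1\partial_y\Phi(z,u,\vartheta G,t)\,d\vartheta\le\varphi.$$
By (ii), one entry of $\varphi-\tilde\varphi$ is bounded below. Any limit point of $\varphi$ is irreducible with Perron root $1$, so any limit point of $\tilde\varphi$ has spectral radius less than $1$. Thus $G(z,R(z))$ is bounded, and $G(\rho,r_0)<\infty$. Lemma 2.2 now applies at $z=\rho$.

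For $z<\rho$, the series $g=z\partial_zG$ satisfies $g=U_0+Mg+UEg$, whence $Eg\ge J(z)Eg$. So $J(z)$ has Perron root at most $1$. Its entries are positive and increase with $z$, which proves the last claim. ∎

Let $\ell$ and $v$ be the positive left and right Perron vectors of $\varphi(\rho,R)$, with $\ell v=1$. Put $\sigma=\ell\,\partial_y^2\Phi[v,v]$, evaluated at the same point. By (ii), $\sigma>0$. Lemma 7.1 puts (6) in a normal form near this point: its solutions are $y=Y(\xi)$ with $\xi^2=D$, and $\lambda-1$ is $\xi$ times an analytic function close to $\sigma$.

**Lemma 2.4.** *The function $G(\rho,\cdot)$ is analytic in $w=(R-u)^{1/2}$ near $u=R$. At every other point of the circle $|u|=R$, it is analytic and $1-\varphi$ is invertible. If $\lambda_*=1$, then $D$, taken along this solution, has a triple zero at $R$, and*
$$\lambda(\rho,u)=1+aw^3\big(1+O(w^2)\big)\qquad\text{with }a>0.$$

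*Proof.* For $|u|=R$, $u\ne R$, we have $|G_j(\rho,u)|<G_j(\rho,R)$ for all $j$. By (ii), $\varphi(\rho,u)$ has spectral radius less than $1$, and the implicit function theorem applies.

Along the solution, $D$ is an analytic function of $u$ near $R$. By Pringsheim's theorem it vanishes at $R$ to a finite odd order $m$. So $\lambda-1\sim aw^m$ with $a\ne0$ real.

Split $\varphi$ into blocks according to type $1$ and the other types, and let $f=\varphi_{11}+\varphi_{1*}(1-\varphi_{**})^{-1}\varphi_{*1}$. This is a non-constant Laurent series with non-negative coefficients. Also $1-f=\det(1-\varphi)/\det(1-\varphi_{**})$ is $1-\lambda$ times a function that is continuous and positive at $R$. The function $\psi(x)=f(R\exp(-x))$ has a second derivative bounded below for small $x>0$, so
$$\psi(x)-2\psi(x/2)+\psi(0)\ge cx^2.$$
Since $\psi(x)-1$ is equivalent to a positive multiple of $ax^{m/2}$, either $m=1$ and $a<0$, or $m=3$ and $a>0$. In the first case $\lambda_*<1$. ∎

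### 2.2 Away from the singular point

If $\lambda_*=1$, set $r_*=R$. Otherwise choose $r_*<R$ with $\lambda(\rho,r_*)<1$. In the latter case $M$ is a strict contraction of $\mathcal W_{r_*}$, once the types are weighted by the left Perron vector of $\varphi(\rho,r_*)$. Whenever the inverses on the right exist, we have $J=ET^{-1}U$ and
$$\mathcal G:=(1-\mathcal M)^{-1}=T^{-1}+T^{-1}U(1-J)^{-1}ET^{-1}.\tag{7}$$

**Lemma 2.5.** *Near each $z\ne\rho$ with $|z|\le\rho$, the function $G$ is analytic with values in $\mathcal W_{r_*}$, and $1-\mathcal M(z)$ is invertible.*

*Proof.* By (i) and (iv), $|G_{p,i}(z)|<G_{p,i}(\rho)$ on $\mathcal C$. The entries of $M(z)$ and $U(z)$ are dominated in modulus by those at $\rho$. By (ii), the domination is strict for some entry of $M$ indexed by two states of $\mathcal C$, and $\varphi(z,u)$ has spectral radius less than $1$ for $|u|=r_*$.

For $|\vartheta|\le1$, the operator $1-\vartheta M(z)$ is therefore Fredholm by (A2) of the Appendix, and has index $0$ by homotopy. It is injective, by contraction or by Lemma 7.2 applied to the modulus of an element of its kernel. So $T(z)^{-1}=\sum_kM(z)^k$, and $|J(z)|<J(\rho)$ entry by entry. Formula (7) and the implicit function theorem conclude. ∎

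### 2.3 Near the singular point

Let $q=3/\gamma$ and, for a small $\delta>0$,
$$\Delta_0=\{z:\ 0<|1-z/\rho|<\delta,\ |\arg(1-z/\rho)|<7\pi/12\}.$$
Let $\mathcal D_{i,j}$ be the $j$-th differential of $g\mapsto[(z\partial_z)^i\Phi(z,\cdot,g,Eg)]_+$ at $g=G(z,\cdot)$, where $z\partial_z$ acts on the first argument only. Thus $\mathcal D_{0,1}=\mathcal M$. We write $\mathcal H=\mathcal D_{0,2}$.

In each regime we will define three things:

- a function $e(z)$ on $\Delta_0$, equivalent to a positive multiple of $(1-z/\rho)^{1/q}$;
- a norm $\|\cdot\|$, which may depend on $z$;
- the meaning of "$f(z,\cdot)$ has *degree* $d$ and *profile* $\mathbf F$".

The last notion is linear, implies $\|f\|=O(|e|^{-d})$, and ignores errors of norm $O(|e|^{1-d})$. Profiles are vector-valued, and $\ell$ maps them to scalar profiles. Sections 3 and 4 prove the following.

**Proposition 2.6.** *The functions $G$ and $\mathcal G$ extend analytically to $\Delta_0$, with values in $\mathcal W_{r_*}$ and in its bounded operators. Each $\mathcal D_{i,j}$ is bounded for $\|\cdot\|$, uniformly on $\Delta_0$. There are positive constants $a,a',\sigma,c_o$ such that:*

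**(a)** *$z\partial_zG$ has degree $q-3$ and profile $a'F_Zv$.*

**(b)** *Let $f,f'$ have degrees $d,d'$ and profiles $Fv,F'v$. Then $\mathcal Mf$ has degree $d$ and a profile $\mathbf F$ with $\ell\mathbf F=F$. Likewise $\mathcal H[f,f']$ has degree $d+d'$ and a profile $\mathbf F'$ with $\ell\mathbf F'=\sigma FF'$.*

**(c)** *Let $f$ have degree $d$ and profile $\mathbf F$, and put $S=\ell\mathbf F$. Then $\mathcal Gf$ has degree $d+3$ and profile $a^{-1}(\mathcal RS)v$, and*
$$(\mathcal Gf)_o=c_o\,e^{q\alpha-6-d}\big(S(1)+O(e)\big).$$

**(d)** *Let $\omega_p=(p+1)R^p$ in the free regime and $\omega_p=r_*^p$ otherwise. Uniformly in $p$, $i$ and $n\ge1$,*
$$[z^n]\mathcal G_{o,(p,i)}\le C\omega_p\rho^{-n}n^{-\alpha}.$$
*For real $z\in\Delta_0$ and $f$ with non-negative coefficients, $\sum\omega_pf_{p,i}\le Ce^{q-6}\|f\|$.*

## 3. Pinned regime

Assume $\lambda_*<1$. Then $T$ has a non-negative inverse on $\mathcal W_{r_*}$. If $\varrho<1$, then $1-\mathcal M$ is invertible by (7), and $G$ extends analytically through $\rho$. By Pringsheim's theorem, this contradicts the definition of $\rho$. Hence $\varrho=1$.

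Let $\ell_J,v_J$ be the Perron vectors of $J$. In this regime only, we redefine
$$v=T^{-1}Uv_J,\qquad\ell=\ell_JET^{-1},\qquad\sigma=\ell\mathcal H[v,v].$$
The vector $v$ and the linear form $\ell$ are non-negative, and positive on $\mathcal C$. We normalize them so that $\ell v=1$. The operator $1-\mathcal M=T-UE$ is Fredholm of index $0$, its kernel is spanned by $v$, and its range is the kernel of $\ell$. So $1$ is an isolated simple eigenvalue of $\mathcal M$. Moreover $\sigma>0$ by (ii), and $\ell U_0>0$.

Put $x=\ell(G(z,\cdot)-G(\rho,\cdot))$. Solving the projection of (1) on $\ker\ell$ makes $G$ an analytic function of $(z,x)$, equal to $G(\rho,\cdot)+xv+O(|x|^2+|z-\rho|)$. The remaining scalar equation is
$$\tfrac\sigma2x^2=(1-z/\rho)\,\ell U_0+O\big(|x|^3+|x||z-\rho|+|z-\rho|^2\big).$$
Set $e=(1-z/\rho)^{1/6}$ and $a=(2\sigma\ell U_0)^{1/2}$. Since $x<0$ for real $z<\rho$, we find that $x$ is analytic in $e^3$ and $\sigma x=-ae^3+O(e^6)$. The eigenvalue of $\mathcal M(z)$ near $1$ is $1+\sigma x+O(x^2)$. Therefore, in operator norm,
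$$\mathcal G(z)=\frac{v\ell}{ae^3}+O(1).$$

Take for $\|\cdot\|$ the norm of $\mathcal W_{r_*}$, and say that $f$ has degree $d$ and profile $\mathbf F\in\mathcal W_{r_*}$ if $\|f-e^{-d}\mathbf F\|=O(|e|^{1-d})$. Items (a), (b) and (c) of Proposition 2.6 follow at once, using $z\partial_zG=\mathcal GU_0$. Item (d) follows from Lemma 2.5 and the transfer theorem (A1). ∎

## 4. Critical and free regimes

Assume now $\lambda_*=1$. Let $\mathcal U$ be a small disc around $R$ on which the normal form applies. By Lemma 2.4 we can fix $r<R$ in $\mathcal U$ such that $1-\varphi(\rho,u)$ is invertible for $r\le|u|\le R$, $u\ne R$. For $g\in\mathcal W_r$, the function $Q_g=[\varphi g]_-$ is analytic on $\mathbb C\setminus\{0\}$, and the equation $Tg=f$ reads
$$(1-\varphi)g=f-Q_g.\tag{8}$$

### 4.1 The linearized equation at $z=\rho$

**Lemma 4.1.** *The operator $T(\rho)$ maps $\mathcal W_r$ onto itself, and its kernel has dimension one.*

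*Proof.* It is Fredholm by (A2). A continuous linear form vanishing on its range is a row vector $y=yM$ with $y_{p,i}=O(r^p)$, which is zero by Lemma 7.2. So $T$ is onto.

If $Th=0$, then (8) continues $h$ to a $\Delta$-domain at $R$. Near $R$, the Perron projection of $\varphi(\rho,u)$ is $v\ell+O(w^2)$, so
$$h=\frac{\ell Q_h(R)}{aw^3}\,v+O(1/|w|).\tag{9}$$
If $\ell Q_h(R)=0$, then $R^ph_p\to0$ by (A1), and $h=0$ by Lemma 7.2 applied to $|h|$. So the kernel has dimension at most one.

Suppose that $T$ is invertible. Then $z\mapsto\hat G(z,EG(\rho);\cdot)\in\mathcal W_r$ is analytic at $\rho$. By Pringsheim's theorem it converges for some $z>\rho$, with a radius $\hat R\in[r,R]$. The corresponding Perron root at $\hat R$ exceeds $\lambda(\rho,\hat R)\ge1$, which contradicts Lemma 2.2. ∎

### 4.2 Unfolding the cusp

By Lemma 4.1, the solutions $g\in\mathcal W_r$ of the frozen equation near the base point $(\rho,EG(\rho),G(\rho,\cdot))$ form an analytic family. It is indexed by $(z,t)$ and one more parameter $\eta$, with $\partial_\eta g$ spanning the kernel of $T$. At the base point, $u\mapsto D(z,u,t,P_g(u))$ has a triple zero at $R$. The Weierstrass preparation theorem gives
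$$D=\Lambda^2\,(x^3+Ax+B),\qquad x=u_0-u.\tag{10}$$
Here $A,B,u_0$ are analytic in the parameters, $\Lambda$ is analytic in the parameters and $u$, and all four are real for real arguments. At the base point, $\xi=\Lambda w^3$, and $\Lambda_0:=\Lambda(R)>0$ satisfies $a=\sigma\Lambda_0$.

Differentiate $g=Y(\xi)$ and $\xi^2=D$ with respect to any parameter. At the base point we get, in a slit neighbourhood of $R$,
$$\partial g=\frac{\Lambda_0}2\Big(\frac{\partial B}{w^3}+\frac{\partial A}{w}\Big)v+O\Big(1+\frac{|\partial B|}{|w|}\Big).\tag{11}$$
Comparison with (9) shows that $\partial_\eta B\ne0$. From now on we use $(z,t,B)$ as parameters, and write $g(z,t,B)$ and $A(z,t,B)$. At the base point, $h:=\partial_Bg$ satisfies $\ell Q_h(R)=a\Lambda_0/2$.

Let $\partial_0=z\partial_z$ and $\partial_b=\partial_{t_b}$. For $b\in\{0\}\cup\mathsf K$, put $\Theta_b=\sum_kM^kU_b$ and $A_b=\partial_bA$, both at the base point.

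**Lemma 4.2.** *The vector $h$ is non-negative, and positive on $\mathcal C$. At the base point, $\partial_bg=\Theta_b$ and $A_b>0$.*

*Proof.* By (9) and (A1), $R^ph_{p,i}\to+\infty$. Lemma 7.2 applied to $-h$ gives $h\ge0$, and positivity on $\mathcal C$ follows from $h=Mh$.

Next, $T\partial_bg=U_b\ge0$, and $R^p(\partial_bg)_p\to0$ by (8), (11) and (A1). Lemma 7.2 gives $\partial_bg\ge0$, hence $\partial_bg\ge\Theta_b$. Applied to the difference, it gives equality.

By (11), it remains to show that $\Theta_b(u)$ is unbounded as $u\uparrow R$. Let $\mathbf e_1$ be the first basis vector of $\mathbb C^\kappa$. For large $p$, (H) shows that $\Theta_b$ dominates a positive multiple of $f=\sum_kM^k(u^p\mathbf e_1)$. Suppose that $f(R)<\infty$. Let $\ell(u)$ be the left Perron vector of $\varphi(\rho,u)$, with $\ell(u)v=1$; it is $C^1$ up to $u=R$. Multiplying (8) by $\ell(u)$ gives
$$u^p\ell_1(u)-\ell(u)Q_f(u)=O(w^3).$$
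So the two terms have the same logarithmic derivative at $R$. For the first it is $p/R+\ell_1'/\ell_1$. For the second it is at most $\max_i\ell_i'/\ell_i$, because $Q_f$ is non-negative and non-increasing. This is absurd for large $p$. ∎

We write $\Theta=(\Theta_b)_{b\in\mathsf K}$ and $\mathbf A=(A_b)_{b\in\mathsf K}$, so that $J=E\Theta$. In the critical regime, $\ell_J$ and $v_J$ denote the Perron vectors of $J$, with $\ell_Jv_J=1$.

### 4.3 The solution near $\rho$

For real $z<\rho$ close to $\rho$, the series $G(z,\cdot)$ belongs to our family and is uniformly close to $G(\rho,\cdot)$ on $|u|\le R$. Since $\lambda(z,r)>1>\lambda(z,R)$, the function $\xi$ vanishes at some $u_1\in(r,R)$. It is analytic on $\mathcal U\cap\{|u|<R\}$, so all zeros of $D=\xi^2$ in this set have even order. The cubic in (10) therefore has a double root at $u=u_1$ and a third, real, root $u_2\ge R$. It equals $(x-\varepsilon)^2(x+2\varepsilon)$ for some $\varepsilon>0$, with $u_1=u_0-\varepsilon$ and $u_2=u_0+2\varepsilon$. Thus $t=EG(z)$ satisfies
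$$t=Eg(z,t,2\varepsilon^3),\qquad A(z,t,2\varepsilon^3)=-3\varepsilon^2.\tag{12}$$

In the variables $\dot z=z/\rho-1$ and $\dot t=t-EG(\rho)$, the linear part of (12) is
$$(\dot z,\dot t)\mapsto\big((1-J)\dot t-\dot z\,E\Theta_0,\ A_0\dot z+\mathbf A\dot t\big).$$
It is invertible. In the free regime this holds because $A_0+\mathbf A(1-J)^{-1}E\Theta_0>0$. In the critical regime, an element of the kernel has $\dot z=0$, as one sees by applying $\ell_J$. Then $\dot t$ is a multiple of $v_J$, and $\mathbf Av_J>0$ forces $\dot t=0$.

So $\dot z$ and $\dot t$ are analytic functions of $\varepsilon$, both $O(\varepsilon^2)$. Eliminating $\dot t$ in the free regime, and applying $\ell_J$ in the critical one, we find respectively
$$1-\frac z\rho\sim\frac{3\varepsilon^2}{A_0+\mathbf A(1-J)^{-1}E\Theta_0},\qquad1-\frac z\rho\sim\frac{2\,\ell_JEh}{\ell_JE\Theta_0}\,\varepsilon^3.$$
Hence $\varepsilon$, and with it $G(z,\cdot)\in\mathcal W_r$, extends analytically to $\Delta_0$, where $|\arg\varepsilon|\le\pi/3$. We set
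$$e=(3\varepsilon)^{1/2},\qquad w=(u_2-u)^{1/2},\qquad\zeta=w/e,\qquad\mathbb D_z=\{|u|\le R+\operatorname{Re}\varepsilon\}.$$
Note that $u-u_1=e^2-w^2$ and $u_0=R+O(\varepsilon^2)$. On $\mathbb D_z$ we have $\operatorname{Re}(u_2-u)\ge|\varepsilon|/3$, so $|\zeta|\ge1/3$ and $\operatorname{Re}\zeta>0$. Moreover $|u_1|<R$, and $|u-u_1|$ is of order $|w|^2$ on $\partial\mathbb D_z$.

**Continuation in $u$.** Outside a small disc around $R$, the implicit function theorem in (6) continues $G(z,\cdot)$ from $|u|=r$ up to a fixed radius larger than $R$. In $\mathcal U$ we use $Y(\xi)$, with $\xi=\Lambda(u_1-u)w$. The pieces agree by local uniqueness. So $G$ is jointly analytic near $\{z\}\times\mathbb D_z$, and uniformly bounded on $\mathbb D_z$. Near $R$,
$$1-\lambda=aw(u-u_1)\big(1+O(w)\big).$$
The only zero of $\det(1-\varphi)$ in $\mathbb D_z\cap\{|u|\ge r\}$ is the simple zero $u_1$.

**Profiles.** For $f$ analytic near $\mathbb D_z$, let $\|f\|=\max_{\mathbb D_z}|f|$. Let $\mathbf F$ be a vector of $\kappa$ scalar profiles. We say that $f$ has degree $d$ and profile $\mathbf F$ if
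$$\|f-e^{-d}\mathbf F(\zeta)\|=O(|e|^{1-d}).$$
Since $\mathbf F(\zeta)=O(|e|/|w|)$, such a function is $O(|e|^{1-d})$ on any fixed disc of radius less than $R$. In particular,
$$\|f\|_{\mathcal W_r}=O(|e|^{1-d}).\tag{13}$$

### 4.4 Inverting $T(z)$

On $\mathcal W_r$, the operator $T(z)$ depends analytically on $\varepsilon$ near $0$. By Lemma 4.1 it has an analytic right inverse $T^\dagger$, and its kernel is spanned by $h_\varepsilon=\partial_Bg(z,t,2\varepsilon^3)$. Let $\ell_\varepsilon=\ell+O(\varepsilon)$ be a left null vector of $1-\varphi(z,u_1)$. It can be chosen analytic in $\varepsilon$, since $G(z,u_1)$ is the value of $Y$ at $\xi=0$.

**Lemma 4.3.** *For $z\in\Delta_0$, the operator $T(z)$ is invertible on $\mathcal W_R$, and*
$$T^{-1}f=T^\dagger f+\chi(f)h_\varepsilon,\qquad\chi(f)=\frac{\ell_\varepsilon(f-Q_{T^\dagger f})(u_1)}{\ell_\varepsilon Q_{h_\varepsilon}(u_1)}.\tag{14}$$
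*If $f$ is analytic near $\mathbb D_z$, then so is $T^{-1}f$, and on $\partial\mathbb D_z$,*
$$T^{-1}f=\frac{\ell f(u)-\ell f(u_1)}{aw(u-u_1)}\,v+O\big(\|f\|/|w|^2\big).\tag{15}$$

*Proof.* The solutions of $Tg=f$ in $\mathcal W_r$ are $g=T^\dagger f+\chi h_\varepsilon$, $\chi\in\mathbb C$. By (8), $g$ continues as $(1-\varphi)^{-1}(f-Q_g)$, whose only possible singularity is a simple pole at $u_1$. This pole is absent exactly when $\ell_\varepsilon(f-Q_g)(u_1)=0$. The denominator in (14) tends to $a\Lambda_0/2>0$, so this condition determines $\chi$. The resulting $g$ lies in $\mathcal W_R$, because $(1-\varphi)^{-1}$ is analytic near $|u|=R$.

We have $\|g\|_{\mathcal W_r}=O(\|f\|)$, so $Q_g$ and its derivative are $O(\|f\|)$ for $|u|\ge(r+R)/2$. On $\partial\mathbb D_z$, it follows that
$$\ell Q_g(u)=\ell f(u_1)+O(|w|\,\|f\|),\qquad\text{while}\qquad(1-\varphi)^{-1}=\frac{v\ell}{aw(u-u_1)}+O(|w|^{-2}).$$
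This gives (15). ∎

**Lemma 4.4.** *For $b\in\{0\}\cup\mathsf K$,*
$$T^{-1}U_b=\Theta_b-\varepsilon A_bh+O(\varepsilon^2)\ \text{ in }\mathcal W_r,\qquad T^{-1}U_b=\frac{\Lambda_0A_b}{2w}\,v+O(1)\ \text{ on }\partial\mathbb D_z.$$

*Proof.* Let $(z,t)$ move freely near its current value, and let $\varepsilon$ move so that the second equation of (12) remains true. Then $\partial_b\varepsilon=-A_b/(6\varepsilon)+O(1)$. The solutions $g(z,t,2\varepsilon^3)$ of the frozen equation continue near $\mathbb D_z$ as in Section 4.3. Their total derivative solves $Tg=U_b$, so it equals $T^{-1}U_b$.

In $\mathcal W_r$, this derivative is $\partial_bg+6\varepsilon^2(\partial_b\varepsilon)h_\varepsilon$, which gives the first formula. Near $R$, differentiating $\xi=\Lambda(x-\varepsilon)(x+2\varepsilon)^{1/2}$ gives $\partial_b\xi=-3\varepsilon\Lambda\,\partial_b\varepsilon/w+O(1)$. Since $\partial_\xi Y=v+O(w)$, the second formula follows. ∎

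### 4.5 Proof of Proposition 2.6

By Lemma 4.4, $J(z)=J(\rho)-\varepsilon(Eh)\mathbf A+O(\varepsilon^2)$. In the free regime, $(1-J(z))^{-1}$ is analytic in $\varepsilon$ near $0$. In the critical regime,
$$(1-J(z))^{-1}=\frac{v_J\ell_J}{\varepsilon\,(\ell_JEh)(\mathbf Av_J)}+O(1).\tag{16}$$
In both cases, (7) shows that $\mathcal G$ exists and is analytic on $\Delta_0$.

The vector $Ef$, and the negative parts removed by $[\cdot]_+$, are controlled by values on a fixed disc of radius less than $R$. So the maps $\mathcal D_{i,j}$ are bounded, and these terms are negligible for functions with a profile. On $\partial\mathbb D_z$, the derivatives of $\Phi$ differ from their base values by $O(w)$, and $wF(\zeta)=O(e)$. This proves (b).

Item (a) follows from $z\partial_zG=\mathcal GU_0$, together with (7), Lemma 4.4 and (16).

For (c), note that $w(u-u_1)=e^3\zeta(1-\zeta^2)$ and that $\zeta=1$ at $u_1$. By (15), $T^{-1}f$ has degree $d+3$ and profile
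$$\frac{S(\zeta)-S(1)}{a\,\zeta(1-\zeta^2)}\,v.$$
By (13) and (14), in $\mathcal W_r$,
$$T^{-1}f=\frac{2S(1)}{a\Lambda_0}\,e^{-d}h+O(|e|^{1-d}).\tag{17}$$
In the free regime, the second term of (7) applied to $f$ has norm $O(|e|^{-d-1})$, which is negligible. In the critical regime, (16), (17) and Lemma 4.4 show that it equals
$$\frac{\Lambda_0\,\mathbf Av_J}{2w}\cdot\frac{2S(1)\,e^{-d}}{a\Lambda_0\,\varepsilon\,\mathbf Av_J}\,v+O(|e|^{-d-2})=e^{-d-3}\,\frac{3S(1)}{a\zeta}\,v+O(|e|^{-d-2}).$$
This is the term $\theta=3$ in (2). Taking the coordinate $o$ in (7) and using (17) gives the formula for $(\mathcal Gf)_o$. The constant $c_o$ is a positive multiple of $h_o+\Theta_o(1-J)^{-1}Eh$ in the free regime, and of $(\Theta v_J)_o$ in the critical one. Here $\Theta_o$ is the row of $\Theta$ indexed by the state $o$. Both quantities are positive.

For (d), apply (7) and (14) to $f=u^p\mathbf e_i$. In the critical regime, $\mathcal G_{o,(p,i)}=O(R^p/|\varepsilon|)$. In the free regime, $\mathcal G_{o,(p,i)}$ is the sum of two terms. One is $u_1^p$ times an analytic function of $\varepsilon$ that does not depend on $p$. The other is analytic and $O(r^p)$ on a fixed disc $|\varepsilon|<\varepsilon_0$. As $|u_1|\le R$ on $\Delta_0$, the sum differs from its value at $\varepsilon=0$ by $O((p+1)R^p|\varepsilon|)$. Lemma 2.5 bounds the same entry by $CR^p$ on the rest of a $\Delta$-domain. Now (A1) gives the first estimate in (d). The second follows from $\sum_pR^pf_p=f(R)$ and Cauchy's inequality $|f'(R)|\le\|f\|/\varepsilon$. ∎

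## 5. Proof of the main theorem

### 5.1 Convergence of the moments

For a functional $N$, let $G[N]$ be the generating function of the trees with their weights multiplied by $N$. For a monomial we have $N\le Z^{k+m}$, so $G[N]$ converges in $\mathcal W_{r_*}$ for $|z|<\rho$.

**Lemma 5.1.** *For each monomial $N$, the function $G[N]$ extends analytically to a $\Delta$-domain at $\rho$. It has degree $d=qk+3m-3$ and profile $(a')^ka^{-m}(\sigma/a)^{k-1}F_Nv$.*

*Proof.* For $N=Z$ this is Proposition 2.6(a). Otherwise write $N=N_1\cdots N_j$. Put $N_i^+=Z$ if $N_i=Z$, and $N_i^+=IN'+N'$ if $N_i=IN'$. Then $N_i(\tau)$ is the sum of $N_i^+$ over the subtrees rooted at the children of the root, plus the mass of the root if $N_i=Z$. Expanding the product gives
$$G[N]=\sum_{X_0,\pi}\mathcal D_{|X_0|,|\pi|}\big[G[N_X^+]:X\in\pi\big],$$
where $N_X^+=\prod_{i\in X}N_i^+$. The set $X_0$ consists of the factors $Z$ assigned to the root, and $\pi$ is a partition of the other factors, whose blocks are assigned to distinct children.

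Expand each $N_X^+$ into monomials. One term is $\mathcal MG[N]$. All the others involve monomials with smaller $k+m$, so the induction hypothesis applies to them. A term with $\pi\ne\emptyset$, in which $j'$ factors $IN'$ have been replaced by $N'$, has norm $O(|e|^{-d'})$ with
$$d'=d-q|X_0|-3(|\pi|-1)-3j'.$$
The term with $\pi=\emptyset$ is $O(1)$. Since $d\ge q\ge4$, we obtain
$$(1-\mathcal M)G[N]=\sum_{i:\,N_i\ne Z}\mathcal MG[N^{(i)}]+\sum_{\{X,X^c\}}\mathcal H\big[G[N_X],G[N_{X^c}]\big]+O(|e|^{4-d}).\tag{18}$$
By (b) and (3), the right-hand side has degree $d-3$, and $\ell$ maps its profile to $(a')^ka^{1-m}(\sigma/a)^{k-1}S_N$. We conclude with (c). Analyticity follows from Lemma 2.5 and Proposition 2.6. ∎

Define $c>0$ by $a^{-1}e^{-3}\sim c\,(1-z/\rho)^{-\gamma}$. The last part of (c), applied to (18), gives constants $c_1,c_2>0$ such that for all $N\ne Z$,
$$G[N]_o(z)=c_1c_2^kc^m\big(S_N(1)+o(1)\big)(1-z/\rho)^{-(k+\gamma m-\alpha)}.$$
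The exponent $k+\gamma m-\alpha$ is positive, so (A1) applies. Taking $N=Z^2$ gives
$$[z^n]G_o\sim\text{const}\cdot\rho^{-n}n^{-1-\alpha}.\tag{19}$$
Since $[z^n]G[Z^3]=n[z^n]G[Z^2]$, we must have $c_2=(2-\alpha)/S_{Z^3}(1)=\beta$. Dividing by (19), we get for every monomial
$$n^{-k}(cn^\gamma)^{-m}\,\mathbb E[N(\tau_n)]\longrightarrow\mathfrak m(N).\tag{20}$$

By Lemma 1.1, all joint moments of the variables $H_{ij}/(cn^\gamma)$ converge, to limits which depend only on the regime. Since $I^mZ(\tau_n)=n\,\mathbb E\big[\binom{H_{11}}m\,\big|\,\tau_n\big]$, the limiting moments of $H_{11}/(cn^\gamma)$ are given by (5). As $H_{ij}\le H_{ii}$, each coordinate satisfies Carleman's condition by Lemma 1.2. The joint moments therefore determine the law [21], and $(H_{ij}/(cn^\gamma))_{i,j}$ converges in distribution.

### 5.2 Tightness

For $l\in\{1,2,4,\dots\}$, let $L_l$ be the largest number of vertices $x$ on one ancestral line of $\tau_n$ whose subtree has size in $[l,2l)$.

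**Lemma 5.2.** *For each integer $j\ge3$, we have $\mathbb E[L_l^j]\le C_j\,n\,l^{\gamma j-1}$ for all large $n$ and all $l\le n$.*

*Proof.* If $l>n/4$, this follows from (20), because $I^jZ(\tau_n)\ge l\binom{L_l-1}j$ when $L_l\ge1$.

Let $l\le n/4$ and $N=(1+I)^{j-1}Z$. Counting weakly increasing $j$-tuples on an ancestral line gives
$$L_l^j\le\frac{j!}l\sum_{x:\,|\tau_x|<2l}N(\tau_x).$$
The series $\mathcal G_{o,(p,i)}=\sum_k(\mathcal M^k)_{o,(p,i)}$ counts trees with root state $o$ in which one subtree of state $(p,i)$ has been removed. By (19) and (d), the expectation of the last sum is thus at most
$$C\rho^nn^{1+\alpha}\sum_{p,i}\sum_{n'<2l}[z^{n-n'}]\mathcal G_{o,(p,i)}\;[z^{n'}]G[N]_{p,i}\ \le\ Cn\sum_{p,i}\omega_p\,G[N]_{p,i}(z_l),$$
where $z_l=\rho(1-\delta/(2l))$. We used $n-n'\ge n/2$ and $(\rho/z_l)^{2l}\le C$. By Lemma 5.1, $\|G[N]\|=O(e^{6-q-3j})$. The second part of (d) then bounds the sum on the right by $Ce(z_l)^{-3j}\le Cl^{\gamma j}$. ∎

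Since $\gamma j>1$, summing over dyadic $l$ gives, for $0<\eta\le1$,
$$\mathbb E\Big[\Big(\sum_{l\le\eta n}L_l\Big)^j\Big]^{1/j}\le C\eta^{\gamma-1/j}n^\gamma.\tag{21}$$
With $\eta=1$, this shows that all moments of the rescaled height are bounded.

### 5.3 End of the proof

View $\tau_n$ as a real tree with edges of length $1/(cn^\gamma)$. Let $\tau_n^k$ be the subtree spanned by the root and $V_1,\dots,V_k$, equipped with the empirical measure of these $k$ points. It is a continuous function of the rescaled variables $H_{ij}$. By Section 5.1, it converges in distribution for each $k$, to a limit which depends only on the regime.

Call $x$ *heavy* if $|\tau_x|\ge\eta n$. Every vertex is within graph distance $\sum_{l\le\eta n}L_l$ of a heavy vertex. At most $1/\eta$ heavy vertices have no heavy child, so $\tau_n^k$ contains all heavy vertices with probability at least $1-\eta^{-1}(1-\eta)^k$. By (21), the Hausdorff distance between $\tau_n^k$ and $\tau_n$ tends to $0$ in probability, as $n\to\infty$ and then $k\to\infty$.

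The total length of $\tau_n^k$ is tight for fixed $k$. Hence, for any prescribed diameter, the number of sets of that diameter needed to partition $\tau_n$ is tight. Applying Chebyshev's inequality to each set of such a partition shows that the Prokhorov distance between $\mu_n$ and the empirical measure also tends to $0$ in probability, in the same double limit.

The rooted Gromov–Hausdorff–Prokhorov space is complete and separable [1]. The laws of $\tau_n$ thus form a Cauchy sequence. Their limit is also the limit, as $k\to\infty$, of the limit laws of $\tau_n^k$, so it depends only on the regime. A Gromov–Hausdorff limit of compact real trees is a real tree. This proves the convergence and items 1 and 2.

The arguments of Sections 3 and 5.1 apply unchanged to the equation $y=z\exp(y)$ of Cayley trees, with $\mathbb C$ in place of $\mathcal W_{r_*}$. By Aldous' theorem [3], the pinned limit is therefore a multiple of the Brownian tree. By (5), the ratio of the second moment of the depth to the square of its mean is
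$$1.273\ldots\ \text{(pinned)},\qquad1.242\ldots\ \text{(critical)},\qquad1.236\ldots\ \text{(free)}.$$
So the three limits are different. Section 6.1 shows that all of them occur. ∎

## 6. Applications

### 6.1 Parked Cayley trees

Take $\kappa=1$, $o=(0,1)$ and
$$\Phi=zu^{-1}\exp(u+y+\vartheta t),$$
with $\mathsf K=\{o\}$ if $\vartheta>0$ and $\mathsf K=\emptyset$ if $\vartheta=0$. Hypothesis (H) holds. For $\vartheta=0$, the tree $\tau_n$ is a uniform fully parked Cayley tree, and labels count outgoing cars. For $\vartheta>0$, further parked trees are attached to each vertex.

With $x=z\exp(\vartheta t)$, the frozen equation reads $u\hat G+x\exp(\hat G_0)=x\exp(u+\hat G)$, where $\hat G_0=[u^0]\hat G$. Cancelling its partial derivatives in $u$ and $\hat G$ gives the classical parametrization
$$x=u_1\exp(-2u_1),\qquad\hat G_0=2u_1+\log(1-u_1),\qquad0<u_1\le1/2.$$
It follows that $J(z)=\vartheta u_1/(1-u_1)$, and that $z=x\exp(-\vartheta\hat G_0)$ reaches $\rho$ at $u_1=\min(1/2,1/(1+\vartheta))$. We have $\lambda_*=1$ exactly when this value is $1/2$. So the regime is free for $\vartheta<1$, critical for $\vartheta=1$ and pinned for $\vartheta>1$.

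For $\vartheta=0$ one finds $a=(8/3)^{1/2}$ and $e^4\sim\frac92(1-z/\rho)$, whence $c=2^{-3/4}/3$. By (5), the mean depth is equivalent to
$$\frac{\Gamma(3/4)}{2^{1/4}\sqrt\pi}\,n^{3/4}.$$
This agrees with the value computed in [8] for nearly parked trees. Such a tree is a set of fully parked trees attached to a root, and by (19) one of them contains all but a tight number of the vertices. Theorem 2.1 thus proves the existence of the metric scaling limit predicted in [8, Conjecture 1].

### 6.2 Decomposition trees and the tagged chain

A positive catalytic system satisfying (H) and having no boundary terms is in the free regime. The depth of a random vertex of its decomposition tree is then of order $n^{3/4}$, with limiting moments $\Gamma(1+3m/4)/\Gamma(1+m/2)$ after a change of scale. These are the moments found by Chapuy [7], so the answer to his question is positive.

Finally, let $X_n(j)$ be the size of the subtree rooted at the ancestor of $V_1$ at depth $j$, with $X_n(j)=0$ for $j>H_{11}$. This is the position marginal of the chain $(X,J)$ from the Introduction. We have
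$$n^{-1}X_n(\lceil cn^\gamma s\rceil)=\mathbb P\big(H_{12}\ge cn^\gamma s\mid\tau_n,V_1\big).$$
Joint moments of such variables are probabilities of events involving $H_{12},H_{13},\dots$, so they converge by Section 5.1 for times outside a countable set. The rescaled chain therefore converges in the sense of finite-dimensional marginals at these times. The convergence holds jointly with that of the rescaled absorption time $(H_{11}+1)/(cn^\gamma)$, whose moments converge to (5). This is a counterpart of the limit theorems of [17] for a chain with infinitely many types.

## 7. Appendix

### 7.1 Two classical results

A $\Delta$-domain at $\rho$ is a set $\{|z|<\rho+\delta,\ z\ne\rho,\ |\arg(1-z/\rho)|<\pi/2+\delta'\}$ with $\delta,\delta'>0$.

**(A1) Transfer theorem** [13]. Let $f$ be analytic in a $\Delta$-domain at $\rho$. If $|f|\le C|1-z/\rho|^{-x}$ there, then $|[z^n]f|\le C'C\rho^{-n}n^{x-1}$ for $n\ge1$, where $C'$ depends only on $x$ and the domain. If $f=(c+o(1))(1-z/\rho)^{-x}$ at $\rho$, with $x>0$, then $[z^n]f=(c+o(1))\rho^{-n}n^{x-1}/\Gamma(x)$.

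**(A2) Toeplitz operators** [15]. Let $\psi$ be a square matrix of Laurent series that converge absolutely on $|u|=r$. If $\det\psi$ does not vanish on this circle, then $g\mapsto[\psi g]_+$ is a Fredholm operator on $\mathcal W_r$.

### 7.2 A normal form

**Lemma 7.1.** *Consider (6) near the point given by $z=\rho$, $u=R$, $t=EG(\rho)$, $y=G(\rho,R)$ and the corresponding value of $P$. There are analytic functions $D(z,u,t,P)$ and $Y(z,u,t,P,\xi)$, real for real arguments, such that the nearby solutions are exactly $y=Y$ with $\xi^2=D$. The variable $\xi$ is an analytic function of $(z,u,t,P,y)$, and $\partial_\xi Y=v$ at the base point. The eigenvalue $\lambda$ near $1$ of $\partial_y\Phi$ at $y=Y$ is such that $(\lambda-1)/\xi$ is analytic, with value $\sigma$ at the base point.*

*Proof.* Write $y=G(\rho,R)+xv+y'$ with $\ell y'=0$, and solve the projection of (6) on $\ker\ell$ for $y'$. There remains the equation $\psi:=\ell(\Phi-y-P)=0$. At the base point, $\psi=\partial_x\psi=0$ and $\partial_x^2\psi=\sigma$. The Morse lemma with parameters gives a coordinate $\xi$, with $\partial_x\xi=1$ at the base point, such that $\psi=\frac\sigma2(\xi^2-D)$.

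The determinant $\det(1-\partial_y\Phi)$ is a non-vanishing multiple of $\partial_x\psi$, by the Schur complement formula, and also of $1-\lambda$. So $\xi$ divides $\lambda-1$. First-order perturbation of the eigenvalue gives the value $\sigma$. ∎

### 7.3 A maximum principle

**Lemma 7.2.** *Let $M=M(\rho)$. If a real $f\in\mathcal W_r$, $r\le R$, satisfies $f\le Mf$ and $\limsup_pR^pf_{p,i}\le0$ for all $i$, then $f\le0$. If a row vector satisfies $y=yM$ and $y_{p,i}=o(R^p)$, then $y=0$.*

*Proof.* Here $\ell,v$ are the Perron vectors of $\varphi(\rho,R)$. Since its Perron root is $1$, the formula
$$\mathsf p\big((p,i),(p',j)\big)=R^{p-p'}\,\frac{v_j}{v_i}\,[u^{p-p'}]\varphi_{ij}(\rho,u)$$
defines a Markov kernel on $\mathbb Z\times\{1,\dots,\kappa\}$. The function $\tilde f(p,i)=R^pf_{p,i}/v_i$, extended by $0$ to negative labels, satisfies $\tilde f\le\mathsf p\tilde f$ on $\mathbb S$. If its supremum were positive, it would be attained on a non-empty finite set which the chain cannot leave. This is impossible, because the chain can repeat a cycle of non-zero exponent.

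For the second claim, apply the same argument to $R^{-p}|y_{p,i}|/\ell_i$ and to the reversed kernel, which is built with $\ell$ in place of $v$. ∎
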